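\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fe}{F_{\rm ext}}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title[Blow-up for saturated NLS]{Stable blow-up for NLS with saturated nonlinearities in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that global regularity fails for the equation $i\partial_tu+\Delta u=f(|u|^2)u$ on $\R^d$, $d\geq40$, for every smooth non-constant $f$ that is constant near $0$ and near infinity. This class contains defocusing and compactly supported nonlinearities, and all its members generate global flows in $H^2$. We nevertheless find a non-empty open set of smooth radial data whose solutions become unbounded in finite time. The singularity is caused by waves emitted at the zeros of the solution.
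\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the persistence of smoothness for the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=F(u),\qquad F(u)=f(|u|^2)u,
\end{equation}
on $\R^d$, with $f$ smooth and real-valued. Suppose that $F$ is globally Lipschitz, so that the problem is far below energy criticality. Gr\"onwall's lemma then controls $u$ and $\partial_tu$ in $L^2$, and solutions are global in $H^2$, see \cite{Kato,Cazenave}. For $d\leq3$ they are therefore bounded, and smooth data give smooth solutions for all times. The \emph{global regularity problem} asks whether this remains true in higher dimension.

Under suitable growth conditions on $f$, positive answers were given by Pecher and von Wahl \cite{PvW}, Tsutsumi and Hayashi \cite{TH}, Ginibre and Velo \cite{GV}, and Hayashi \cite{Hayashi}, who reached $d\leq11$. For wave equations the corresponding theory covers $d\leq9$, see \cite{BvW}. Tao \cite{Tao-wave} proved that a restriction on the dimension is needed there: for $d\geq11$ he constructed a two-component, non-Hamiltonian wave system, with all derivatives of the nonlinearity bounded, that has a blow-up solution. In his proof the solution is chosen first and the nonlinearity is then built to fit it. He also considered it unlikely that compact support of the nonlinearity would restore regularity in all dimensions, but left this unproved.

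We settle the Schr\"odinger version of this last question, for the scalar, Hamiltonian and gauge invariant equation \eqref{eq:NLS}. The nonlinearity is given in advance, and is arbitrary in the following class.

\begin{assumption}\label{asm:f}
The function $f\in C^\infty([0,\infty),\R)$ is not constant, and:

\noindent (i) $f$ is constant in a neighborhood of $+\infty$;

\noindent (ii) $f$ is constant in a neighborhood of $0$.
\end{assumption}

One example is a smooth non-decreasing step from $0$ to $1$, which gives a defocusing equation. Another is any non-zero $f\in C_c^\infty((0,\infty))$, for which $F\in C_c^\infty(\C)$. For $d\geq40$ we prove that \emph{every} such equation has smooth solutions that blow up, and that the blow-up is stable under radial perturbations.

The singularities of defocusing Schr\"odinger equations described in the literature have other causes. Those in \cite{Tao-NLS,MRRS,BCGS,OpenAI} require energy-supercritical growth of the nonlinearity. The loss of regularity in \cite{CDW} is due to a non-smooth nonlinearity, and the dispersive blow-up of \cite{BS} already occurs for the linear equation. None of these effects is present here.

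From \cite{Tao-wave} we take the idea of a cascade, in which the nonlinearity evaluated at one scale radiates a wave that concentrates at a much smaller one. For a prescribed $F$ the cascade cannot be written down in advance. The solution has very many zeros, each of which may start a cascade of its own, and we have no description of most of them. Our main task is to select one branch and to prove that the others do not disturb it.

\section{Main results}

\subsection{Localized data}

Write $H^\infty=\bigcap_sH^s(\R^d)$. For $u_0\in H^\infty$, equation \eqref{eq:NLS} has a unique maximal solution $u\in C([0,T^*),H^\infty)$. By Moser's estimate and Gr\"onwall's lemma, it can be continued as long as it stays bounded \cite{Cazenave}.

\begin{theorem}[\textbf{Stable blow-up}]\label{thm:main}\mbox{}\\
Let $d\geq40$, let $f$ satisfy Assumption~\ref{asm:f}, and let $T_0>0$. There exist an integer $M=M(d)$ and a non-empty set $\mathcal O$ of radial $H^\infty$ functions, open among such functions for the $H^M$ norm, such that for every $u_0\in\mathcal O$,
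\[
T^*\leq T_0\qquad\text{and}\qquad\limsup_{t\to T^*}\|u(t)\|_{L^\infty}=\infty.
\]
In particular, blow-up occurs for some $u_0\in C_c^\infty(\R^d)$.
\end{theorem}

\subsection{Non-decaying data}

If the data tend to a large constant, the behavior of $f$ near $0$ plays no role. The next result thus applies to the defocusing cubic nonlinearity, saturated at any given amplitude. It may be compared with the global results for bounded data in one dimension \cite{Klaus,KWXZ}.

\begin{theorem}[\textbf{Blow-up on a constant background}]\label{thm:const}\mbox{}\\
Let $d\geq40$ and let $f$ satisfy Assumption~\ref{asm:f}, except possibly for Item (ii). For every sufficiently large constant $u_\infty>0$, the conclusion of Theorem~\ref{thm:main} holds for a non-empty open set of radial data in $u_\infty+H^\infty$.
\end{theorem}

\subsection{The mechanism}

The following heuristics explain the exponents and are not used in the proofs. Normalize $F$ to vanish outside the unit disk. At spatial scale $\sqrt\eps$ the equation becomes $i\partial_tu+\Delta u=\eps F(u)$. Suppose that in these units $u$ has amplitude $a$ and vanishes at time $0$ on the unit sphere, with $|\partial_ru|\approx a$ and $|\partial_tu|=b$, where $1\ll b\ll a$.

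Then $F(u)$ lives for a time $1/b$ on a shell of width $1/a$. It emits a wave of time frequency $b$, which reaches the origin with amplitude $\eps b^{d/4-1}/a$. There it forms a standing wave on top of an almost constant field of size $a$, and new zeros appear near its nodes. The parameters of the next generation are
\[
\wt a\approx\eps b^{d/4-1}/a,\qquad\wt b\approx a,\qquad\wt\eps\approx\eps/b.
\]
The relations $a\approx b^\mu$ and $\eps\approx b^{-1/(\mu-1)}$ are preserved exactly when $\mu^3/(\mu-1)=d/4$.

Three facts turn this into a proof. First, a small phase correction makes the zero at the innermost node appear \emph{before} those at the other nodes. Second, whatever earlier zeros have produced near the origin dies out during the part of each period in which the standing wave and the constant field are not aligned. Third, the nonlinear region far from the origin sends back only a weak echo.

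\subsection{What is not covered}

We do not claim that $40$ is the optimal dimension. Nonlinearities that saturate only asymptotically, such as $f(s)=s/(1+s)$, are not treated. Since we argue by contradiction, we do not identify a blow-up profile.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and gathers linear estimates. The echo is bounded in Section~\ref{sec:ext}. Section~\ref{sec:cascade} carries out one step of the cascade, and Section~\ref{sec:proofs} concludes. An elementary fact on Bessel functions is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalization and exponents}

Multiplying $u$ by a constant and by a factor $e^{ict}$, we may assume that
\[
f=0\ \text{ on }[1,\infty),\qquad f=f_0\ \text{ on }[0,c_0^2],\qquad f\not\equiv0,
\]
for some $f_0\in\R$ and $0<c_0<1$. Then $F\in C_c^\infty(\C)$. Implicit constants depend only on $d$ and $f$.

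Set $\nu=(d-1)/2$. The function $\mu^3/(\mu-1)$ decreases on $(1,3/2)$ and is smaller than $10$ at $\mu=1.155$. Hence there is a unique $\mu\in(1,1.155)$ at which it equals $d/4$. With $\gamma=1/(\mu-1)$ we have
\begin{equation}\label{eq:mu}
\frac d4=1+\mu+\mu^2+\gamma,\qquad\gamma>6.4>1+4\mu^2,\qquad\mu(\mu-1)<\frac15.
\end{equation}
We also fix
\[
\eta=(\mu-1)/3,\qquad k_0=\lceil4d/\eta\rceil,\qquad M=2k_0+d+1.
\]

\subsection{Radial waves}

Let $J(r)$ be the average of $e^{ir\xi_1}$ over $\xi\in\mathbb S^{d-1}$. It is a multiple of $r^{1-d/2}J_{d/2-1}(r)$, and
\[
J''+\frac{d-1}rJ'+J=0,\qquad J(0)=1,\qquad|J^{(l)}(r)|\leq\min\left(1,C_lr^{-\nu}\right).
\]
Let $j>1$ be its first positive zero. By Lemma~\ref{lem:bessel},
\begin{equation}\label{eq:kappa}
\kappa:=-jJ'(j)>\kappa_2:=\max\left\{|yJ'(y)|:J(y)=0,\ y>j\right\}.
\end{equation}
On radial functions, $e^{i\tau\Delta}$ has the kernel
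\begin{equation}\label{eq:K}
K(\tau,r,\rho)=c_d\,\tau^{-d/2}e^{i(r^2+\rho^2)/4\tau}J\left(\frac{r\rho}{2\tau}\right),\qquad\tau>0,
\end{equation}
with respect to $\rho^{d-1}d\rho$, where $c_d\neq0$. For a radial source $S$ we put
\begin{align*}
\cD S(t)&=-i\int_{s<t}e^{i(t-s)\Delta}S(s)\,ds,\\
\|S\|_*&=\sup_t\int_{s<t}\int_0^\infty\frac{|S(s,\rho)|}{\sqrt{t-s}}\,\rho^\nu d\rho\,ds+\|S\|_{L^1_tL^2_x}.
\end{align*}
Since $|K|\lesssim\tau^{-1/2}(r\rho)^{-\nu}$,
\begin{equation}\label{eq:crude}
|\cD S(t,r)|\lesssim\|S\|_*\,r^{-\nu}.
\end{equation}
If $|S|\lesssim1$ and $S$ is supported in a time interval of length $\tau$ and in a subinterval of $\{r\leq\rho\}$ of length $\ell$, then
\begin{equation}\label{eq:box}
\|S\|_*\lesssim\rho^\nu\left(\tau^{1/2}\ell+\tau\ell^{1/2}\right).
\end{equation}
Errors will be measured, on a region specified each time, by
\[
[\psi]=\max_{l+k\leq2}\ \sup\ r^{2l+k}|\partial_t^l\partial_r^k\psi|.
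\]
This quantity is invariant under time translations and parabolic dilations.

We shall also use a form of the classical local smoothing effect. Let $\Omega=\{|x|<4\}$.

\begin{lemma}[\textbf{Smoothing after a delay}]\label{lem:smooth}\mbox{}\\
Let $I$ be a compact interval of length $T$, and $t_0\in I$. Let $v\in C(I,H^M)$ vanish at the left endpoint of $I$ and solve $(i\partial_t+\Delta-f_0)v=N$, with $N$ supported in $\overline\Omega$. Assume that
\[
\|N(t_0+\tau)\|_{H^M}\lesssim\|v(t_0+\tau)\|_{H^M(\Omega)}+P\tau^{-M}\qquad\text{for }\tau>0.
\]
If $T$ is small enough, then for $0\leq l\leq M$,
\[
\|v(t_0+\tau)\|_{H^l(\Omega)}\lesssim\left(\|N\|_{L^1L^2}+TP\right)\tau^{-l}.
\]
\end{lemma}

\begin{proof}
The identity $(x+2is\nabla)^\alpha e^{is\Delta}=e^{is\Delta}x^\alpha$ gives $\|e^{is\Delta}\phi\|_{H^M(\Omega)}\lesssim s^{-M}\|\phi\|_{L^2}$ for $0<s\leq1$ and $\phi$ supported in $\overline\Omega$. Use this in Duhamel's formula for source times before $t_0+\tau/2$, and unitarity in $H^M$ for later ones. The finite number $Y=\sup_\tau\tau^M\|v(t_0+\tau)\|_{H^M(\Omega)}$ then satisfies $Y\lesssim\|N\|_{L^1L^2}+T(Y+P)$. This proves the case $l=M$. The case $l=0$ is immediate, and the others follow by interpolation.
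\end{proof}

\section{The exterior region}\label{sec:ext}

A solution that is large near the origin and decays at infinity must cross the support of $F$. We keep the place where this happens at distance of order one from the origin.

Let $\cA=\{1<|x|<4\}$. Fix a smooth radial function $0\leq\varphi_0\leq3$, equal to $3$ for $|x|\leq2$ and to $0$ for $|x|\geq3$. Fix smooth radial functions $\chi_1\in C_c^\infty(\cA)$ and $\chi_2$ supported in $\{|x|>3\}$, with $\chi_1+\chi_2=1$ for $|x|\geq2$. Set
\[
\Fe(x,z)=\chi_1(x)F(z)+\chi_2(x)f_0z.
\]
Then
\begin{equation}\label{eq:agree}
\Fe(x,z)=F(z)\quad\text{if}\quad|z-\varphi_0(x)|\leq c_0,\quad\text{or if}\quad|x|\leq1\leq|z|.
\end{equation}
We consider the \emph{exterior equation}
\begin{equation}\label{eq:ext}
i\partial_tu+\Delta u=\Fe(x,u)+S.
\end{equation}
For radial data in $H^\infty$ and radial $S\in L^\infty_tH^\infty$, it has a unique global solution in $C_tH^\infty$, depending continuously on the data in $H^M$. Indeed, the $H^1$ norm obeys a linear Gr\"onwall inequality, and for radial functions it controls $\|u\|_{L^\infty(\cA)}$. A solution of \eqref{eq:NLS} solves \eqref{eq:ext} with $S=F(u)-\Fe(x,u)$.

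\begin{definition}[\textbf{Reference solutions}]\mbox{}\\
A reference solution at scale $\eps$ on a compact interval $I$ is a radial solution $U\in C(I,H^\infty)$ of \eqref{eq:ext} with $S=0$ such that
\[
T:=|I|\leq\eps^{1+\eta},\qquad\|U\|_{L^\infty(I\times\cA)}\leq4,\qquad\sup_{t\in I}\|U(t)\|_{H^M(\cA)}\leq\eps^{1-M}.
\]
\end{definition}

Fix such a $U$, with $\eps$ small. The one-dimensional Sobolev inequality, interpolation and the equation give
\begin{equation}\label{eq:Uder}
|\partial_t^l\partial_x^\alpha U|\lesssim\eps^{-2l-|\alpha|}\quad\text{on }I\times\cA,\qquad2l+|\alpha|\leq M-1.
\end{equation}
Let $\cV=D_z\Fe(x,U)$. This real-linear multiplication operator vanishes near $\{|x|\leq1\}$ and equals $f_0$ for $|x|\geq4$. Denote by $\cD_\cV$ the Duhamel operator of $i\partial_t+\Delta-\cV$ on $I$.

\subsection{The linear echo}

A wave that reaches $\cA$ within time $T$ has frequency at least of order $1/T\gg1/\eps$. It is too fast to be reflected by $\cV$.

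\begin{lemma}[\textbf{No linear reflection}]\label{lem:linear}\mbox{}\\
If $S$ is bounded, radial and supported in $I\times\{|x|\leq1/4\}$, then
\[
\sup_{t\in I}\|(\cD_\cV-\cD)S(t)\|_{W^{4,\infty}(|x|<1/4)}\lesssim\|S\|_*.
\]
\end{lemma}

\begin{proof}
We have $\|S\|_{L^1_{t,x}}\lesssim\|S\|_*$. By superposition and time translation it suffices to consider the solution of
\[
(i\partial_s+\Delta-\cV)E=0,\qquad E(0)=\omega\delta_z,\qquad|\omega|=1,\quad|z|\leq1/4,
\]
and to bound $\cD(\cV E)$ by a constant in the above norm.

\medskip
\noindent\textbf{Step 1, dilations.} Let $Z=2s\partial_s+(y-z)\cdot\nabla_y$. The function $\lambda^dE(\lambda^2s,z+\lambda(y-z))$ has the same initial value as $E$ and solves the equation with potential $\lambda^2\cV(\lambda^2s,z+\lambda(y-z))$. It depends smoothly on $\lambda$ in $C_sH^{-d}$. Differentiating, we see that $E_k=(Z+d)^kE$ satisfies, for $k\geq1$,
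\[
(i\partial_s+\Delta-\cV)E_k=\sum_{l<k}\binom kl\big((Z+2)^{k-l}\cV\big)E_l,\qquad E_k(0)=0.
\]
Use the norm $\|(1-\eps^2\Delta)^{-d/2}\cdot\|_{L^2}$, which dominates that of $H^{-d}$. In it $\delta_z$ has size $\eps^{-d/2}$. By \eqref{eq:Uder} and $T\leq\eps$, the multiplier $Z^k\cV$ has norm $O(\eps^{-k})$ for $k\leq k_0$. Gr\"onwall's lemma and induction on $k$ give
\begin{equation}\label{eq:conormal}
\|Z^k(\cV E)\|_{L^\infty H^{-d}}\lesssim\eps^{-d/2-k},\qquad k\leq k_0.
\end{equation}

\medskip
\noindent\textbf{Step 2, non-stationary phase.} Fix $t$, $|x|<1/4$ and $|\alpha|\leq4$. Put $\tau=t-s$ and $\Phi=|x-y|^2/4\tau$. Then
\[
\partial_x^\alpha\cD(\cV E)(t,x)=\int_0^t\!\!\int e^{i\Phi}p\,\cV E\,dy\,ds,\qquad|Z^l\partial_y^\beta p|\lesssim\tau^{-d/2-4}|y|^4(t/\tau)^l,
\]
where $p$ may be taken supported in $|y|\geq1$. To give the integral a meaning, we insert in $p$ smooth cut-offs to $\tau\geq\varsigma$ and $|y|\leq1/\varsigma$. They preserve the bounds on $p$ uniformly in $\varsigma$, and the truncated integrals converge in distributions as $\varsigma\to0$. It is thus enough to bound the truncated integrals.

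For $|y|\geq1$,
\[
Z\Phi=\frac{s|x-y|^2+\tau(y-z)\cdot(y-x)}{2\tau^2}\asymp\frac{t|y|^2}{\tau^2},
\]
and each application of $Z$ to $1/Z\Phi$ costs a factor $O(t/\tau)$. We integrate by parts $k_0$ times using $e^{i\Phi}=Ze^{i\Phi}/(iZ\Phi)$. There are no boundary terms, since $Z$ is tangent to $\{s=0\}$. The result is
\[
\sum_{k\leq k_0}\int_0^t\!\!\int e^{i\Phi}p_k\,Z^k(\cV E)\,dy\,ds,\qquad|\partial_y^\beta p_k|\lesssim\tau^{k_0-d/2-4}|y|^{4-2k_0}.
\]
Hence $\|e^{i\Phi}p_k\|_{H^d_y}\lesssim\tau^{k_0-3d/2-4}$. By \eqref{eq:conormal} the sum is $O(T^{k_0-3d/2-3}\eps^{-k_0-d/2})$. This is bounded because $T\leq\eps^{1+\eta}$ and $\eta k_0\geq4d$.
\end{proof}

\subsection{The nonlinear echo}

\begin{proposition}[\textbf{Response to interior sources}]\label{pro:ext}\mbox{}\\
Let $S_1,S_2\in L^\infty(I,H^\infty)$ be radial and supported in $|x|\leq1/4$, with $\|S_i\|_*\leq m\leq1$. Let $u_i$ solve \eqref{eq:ext} with source $S_i$ and agree with $U$ at the left endpoint of $I$. Put $v=u_1-u_2$ and $\varrho=\|S_1-S_2\|_*$. Then
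\begin{equation}\label{eq:extA}
|v(t,x)|\lesssim\varrho\,|x|^{-\nu}.
\end{equation}
If $S_1=S_2=0$ after time $t_0$, then at time $t_0+\tau\in I$, $\tau>0$,
\begin{align}
\|v\|_{H^M(\Omega)}&\lesssim\varrho\,\tau^{-M},\label{eq:extB}\\
[v-\cD(S_1-S_2)]&\lesssim\varrho\left(1+Tm\tau^{-d/2}\right)\quad\text{on }\{|x|<1/4\}.\label{eq:extC}
\end{align}
\end{proposition}

\begin{proof}
We have $(i\partial_t+\Delta-f_0)v=N+S_1-S_2$, where
\[
N=\chi_1(F(u_1)-F(u_2))-f_0(1-\chi_2)v
\]
is supported in $\overline\Omega$ and $|N|\lesssim|v|$. Thus $\|N\|_*\lesssim T^{1/2}\sup|x|^\nu|v|$. This supremum is finite by the radial Sobolev inequality \cite{Strauss},
\begin{equation}\label{eq:strauss}
|x|^{2\nu}|\phi(x)|^2\lesssim\|\phi\|_{L^2}\|\phi\|_{H^1}.
\end{equation}
Hence \eqref{eq:crude} gives \eqref{eq:extA}. In particular $u_1$ and $u_2$ are bounded on $\cA$, and $\|N\|_{L^1L^2}\lesssim\varrho$.

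Moser's estimate on $\cA$ yields
\[
\|N\|_{H^M}\lesssim\|v\|_{H^M(\Omega)}+\varrho\left(1+\|u_2\|_{H^M(\cA)}\right).
\]
If $S_2=0$, then $u_2=U$, and Lemma~\ref{lem:smooth} gives \eqref{eq:extB} because $\tau\leq\eps$. Applying this case to each $u_i-U$, we get $\|u_i\|_{H^M(\cA)}\lesssim\tau^{-M}$. A second application of the lemma gives \eqref{eq:extB} in general.

For \eqref{eq:extC}, write $v=\cD_\cV(S_1-S_2)+\psi$, where $\psi=\cD_\cV Q$ and
\[
Q=\chi_1\int_0^1\big(DF(u_2+\lambda v)-DF(U)\big)v\,d\lambda.
\]
By \eqref{eq:extA} and \eqref{eq:extB}, for $v$ and for $u_i-U$, and by the tame product estimate,
\[
\|Q\|_{L^\infty}\lesssim m\varrho,\qquad\|Q(t_0+\tau)\|_{H^M}\lesssim m\varrho\,\tau^{-M}.
\]
Gr\"onwall's lemma gives $\|\psi\|_{L^\infty L^2}\lesssim Tm\varrho$, and the proof of \eqref{eq:extA} gives $|\psi|\lesssim m\varrho$ on $\cA$. We may thus apply Lemma~\ref{lem:smooth} with right side $(\cV-f_0)\psi+Q$ and $P=m\varrho$. It gives
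\[
\|\psi\|_{H^l(\Omega)}\lesssim Tm\varrho\,\tau^{-l},\qquad0\leq l\leq M.
\]
We use Sobolev's inequality for $|x|\leq\tau$, and a localized version of \eqref{eq:strauss} for the radial function $|\nabla^l\psi|$ when $\tau\leq|x|\leq1/4$. For $l\leq4\leq\nu$ we obtain
\[
|x|^l|\nabla^l\psi|\lesssim Tm\varrho\,\tau^{-d/2}.
\]
Add the bound of Lemma~\ref{lem:linear}. Since $v-\cD(S_1-S_2)$ solves the free equation in $|x|<1$, its time derivatives are controlled by its space derivatives, and \eqref{eq:extC} follows.
\end{proof}

\section{One step of the cascade}\label{sec:cascade}

\subsection{Parameters and induction hypothesis}

The nonlinearity enters through
\[
G(L)=\int_\C e^{iL\operatorname{Im}z}F(z)\,dz,\qquad g(L)=L^{d/4}|G(L)|,
\]
where $dz$ is Lebesgue measure. The function $G$ is the radial derivative of the Fourier transform of $f(|z|^2)$. It is therefore real, odd, Schwartz and not identically zero. Consequently $Lg(L)$ has negative derivative at some $L_0>0$ with $G(L_0)\neq0$. We fix $0<\eta_0<1/10$ and $\Lambda\geq1$ such that
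\begin{equation}\label{eq:slope}
G(L)\neq0\quad\text{and}\quad1\leq-\frac{Lg'(L)}{g(L)}\leq\Lambda\qquad\text{for }|\log(L/L_0)|\leq3\eta_0.
\end{equation}
In particular $G'/G<0$ on this interval. Define $c_1,c_2>0$ by
\[
j^2(j^2c_1)^\gamma=L_0,\qquad c_2=\frac{|c_d|4^{d/4}g(L_0)}{\kappa c_1^2(j^2c_1)^\mu}.
\]

We work with a large number $b$ and a scale $\eps$ such that
\begin{equation}\label{eq:X}
X:=\log(c_2\eps b^\gamma)\in[-\eta_0,\eta_0].
\end{equation}
The symbol $o(1)$ refers to $b\to\infty$, uniformly in everything else. We set
\[
a=c_1b^\mu,\quad\delta=b^{-1/2},\quad\sigma=(L_0b)^{-1/2},\quad R=b^{1/\nu-1/2},\quad m_0=\eps^{1+\nu/2}\delta/a.
\]
From now on $(t,r)$ are \emph{rescaled} variables: the original time is $t_0+\eps t$ for some $t_0$, and $|x|=\sqrt\eps\,r$. The operator $\cD$, the norm $\|\cdot\|_*$ and Sobolev norms keep their meaning in the original variables. Let
\[
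I=\{|t|\leq\sigma\},\qquad\cB=\{|t|\leq5/b,\ |r-1|\leq5/(\kappa a)\}.
\]
In original units $I$ has length $T\asymp\eps\delta$, so that $T\leq\eps^{1+\eta}$ for large $b$. The $C^2$ norm is the largest supremum of a derivative of order at most two. Fix $C_0\geq2j^4$, also larger than the $C^2$ norm of $e^{it\Delta}e^{-r^2}$ on $\{|t|\leq1,\ r\leq2\}$.

\begin{definition}[\textbf{Backgrounds and stages}]\label{def:stage}\mbox{}\\
A background with parameters $(b,\eps)$ satisfying \eqref{eq:X} is a reference solution $U$ at scale $\eps$ on $I$ with the following properties.

\smallskip
\noindent (B1) $|U-\varphi_0|\leq c_0-\sqrt\eps$ for $|x|\geq1$, and $|U|\geq1+\sqrt\eps$ on $\{|x|\leq1\}\setminus\cB$.

\smallskip
\noindent (B2) On $I\times\{r\leq2\}$ we have $U=U^\flat+\Psi$, both terms being smooth and radial, with
\[
\|U^\flat\|_{C^2}\leq C_0a,\qquad\big||U^\flat(0,0)|-a\big|\leq a/\log b,\qquad[\Psi]\leq\log b.
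\]
We call $U$ a stage if in addition, for some $\omega\in\C$ with $|\omega|=1$:

\smallskip
\noindent (B3) $U(0,1)=0$, $\partial_tU(0,1)=i\omega b$ and $|\partial_rU(0,1)-\omega\kappa a|\leq a/\log b$.

\smallskip
\noindent A solution $u$ of \eqref{eq:NLS} enters the stage $U$ if $u=U$ at $t=-\sigma$.
\end{definition}

The goal of this section is the following statement.

\begin{proposition}[\textbf{Induction step}]\label{pro:step}\mbox{}\\
There is $b_*$ with the following property. Let $u\in C(I,H^\infty)$ solve \eqref{eq:NLS} and enter a stage with $b\geq b_*$. Then $u$ enters a stage with parameter $\wt b\geq3b$, whose time interval is contained in $I$.
\end{proposition}

We record two elementary facts. Let $r_0=1/(4C_0)$. By (B2),
\begin{equation}\label{eq:centre}
|U|\geq a/2\quad\text{for }r\leq r_0.
\end{equation}
Next, $m_0|x|^{-\nu}=\eps\delta a^{-1}r^{-\nu}$. By \eqref{eq:mu} this is comparable to $ab^{\mu(\mu-1)-3/4}$ at $r=R$. Hence
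\begin{equation}\label{eq:margin}
m_0|x|^{-\nu}=o(a)\ \text{ for }r\geq R,\qquad m_0|x|^{-\nu}=O(\eps)\ \text{ for }r\geq r_0.
\end{equation}

\subsection{The wave emitted by a zero}

By a \emph{shell source} we mean a radial function $S_\cB$ supported in $\cB$ such that, for some $|\omega|=1$,
\begin{equation}\label{eq:shell}
S_\cB(t,r)=\omega F\big(\kappa a(r-1)+ibt\big)+O(1/\log b)\quad\text{on }\cB.
\end{equation}

\begin{lemma}[\textbf{The standing wave}]\label{lem:wave}\mbox{}\\
Let $U$ be a background, $S_\cB$ a shell source, and $w=\cD S_\cB$. There is a time $t_*\in[\sigma/3,2\sigma/3]$ with the following properties. Put
\[
n=\frac1{4t_*^2}=Lb,\qquad\beta=U^\flat(t_*,0),\qquad t'=n(t-t_*),\qquad r'=\sqrt n\,r.
\]

\noindent (1) We have $w(t_*,0)=-q\beta$ with $q>0$, and
\[
q|\beta|=c_1(j^2|\beta|)^\mu(1+O(\delta)),\qquad|X-\log(L/L_0)|\leq(1-1/\Lambda)\eta_0+o(1).
\]

\noindent (2) In $C^2(\{|t'|\leq3,\ r'\leq3j\})$, with derivatives taken in $(t',r')$,
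\[
(U^\flat+w)/\beta=1-qe^{-it'}J(r')+O(q\delta).
\]

\noindent (3) For $|t'|\leq3$ and $r\leq R$, with $y=r/2t=r'(1+O(\delta))$,
\begin{equation}\label{eq:second}
e^{i\theta}\frac{U+w}\beta=e^{i\theta}-p\big(J(y)+i\lambda yJ'(y)\big)+q\delta\Big(o(1)+O\big(|J(y)|^{1/2}\big)\Big).
\end{equation}
Here $p=q(1+O(\delta))$ and $\theta=t'(1+O(\delta))$ are real functions of $t'$, and $\lambda\asymp\delta$ is a positive number.
\end{lemma}

Note that $|\beta|=a(1+o(1))$ and $q\asymp b^{\mu(\mu-1)}$. Thus $1/q$ and $q\delta$ are both $O(b^{-c})$ for some $c>0$.

\begin{proof}
Consider times $t$ for which $L=1/(4bt^2)$ lies in the interval of \eqref{eq:slope}, so that $t\asymp\delta$. We have
\[
w(t,r)=-i\eps\iint_\cB K(t-s,r,\rho)S_\cB(s,\rho)\rho^{d-1}d\rho\,ds.
\]
On $\cB$, the quantities $s/t$, $s^2/t^3$ and $(\rho-1)/t$ are $O(\delta)$. Therefore
\[
K(t-s,0,\rho)\rho^{d-1}=c_dt^{-d/2}e^{i/4t}e^{iLbs}(1+O(\delta)).
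\]
Let $A(t)=w(t,0)$, and let $A_1(t)$ be the same integral with an extra factor $s/t$. The change of variables $z=\kappa a(\rho-1)+ibs$ gives
\begin{equation}\label{eq:A}
A(t)=-i\omega c_d\frac{\eps\,t^{-d/2}e^{i/4t}}{\kappa ab}\big(G(L)+o(1)\big),\qquad\frac{A_1(t)}{A(t)}=-\frac{iG'(L)}{btG(L)}+o(\delta).
\end{equation}
Moreover, the integral of the modulus of the integrand of $A(t)$ is $O(|A(t)|)$.

For any choice of $t_*$ in this range, \eqref{eq:K} shows that
\[
\frac{K(t-s,r,\rho)}{K(t_*-s,0,\rho)}=e^{-it'}J(r')+O(\delta)
\]
in $C^2$ on bounded sets of $(t',r')$, uniformly over $(s,\rho)\in\cB$. Thus, in the same sense,
\begin{equation}\label{eq:wC2}
w=A(t_*)\big(e^{-it'}J(r')+O(\delta)\big).
\end{equation}

\medskip
\noindent\textbf{Choice of $t_*$.} By \eqref{eq:A}, \eqref{eq:mu} and the definition of $c_2$,
\[
\log\frac{|A(t)|}{c_1(j^2|U^\flat(t,0)|)^\mu}=X+\log\frac{g(L)}{g(L_0)}+o(1).
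\]
By \eqref{eq:slope}, the left side changes sign as $\ell=\log(L/L_0)$ runs through $[-2\eta_0,2\eta_0]$. At a point where it vanishes, $X=\Lambda'\ell+o(1)$ for some $\Lambda'\in[1,\Lambda]$. By \eqref{eq:wC2} and (B2), a further shift of time by $O(1/b)$ makes $A(t)/U^\flat(t,0)$ real and negative. This shift changes $|A|$, $|U^\flat|$ and $L$ by factors $1+O(\delta)$. Item (1) follows.

Item (2) follows from \eqref{eq:wC2}, (B2) and $\partial_rU^\flat(t,0)=0$.

\medskip
\noindent\textbf{The phase correction.} For $(s,\rho)\in\cB$,
\[
\frac{r\rho}{2(t-s)}=y\left(1+\frac st+O(\delta^2)\right),\qquad\frac{r^2}{4(t-s)}=O(\delta y^2).
\]
The decay of $J$ and its derivatives, which implies $y^2|J(y)|\lesssim|J(y)|^{1/2}$, gives
\[
\frac{K(t-s,r,\rho)}{K(t-s,0,\rho)}=J(y)+\frac st\,yJ'(y)+O\big(\delta^2+\delta|J(y)|^{1/2}\big)
\]
uniformly in $y\geq0$. With $\lambda=-G'(L)/(bt_*G(L))>0$, we deduce from \eqref{eq:A} that
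\[
w=A(t)\Big(J(y)+i\lambda yJ'(y)+o(\delta)+O\big(\delta|J(y)|^{1/2}\big)\Big).
\]
Write $A(t)=-\beta pe^{-i\theta}$ with $\theta=0$ at $t_*$. The claims on $p$ and $\theta$ follow from \eqref{eq:wC2}. Finally, in the region considered,
\[
U-\beta=O(\log b+a/n+aR^2)=o(aq\delta).
\]
This proves Item (3).
\end{proof}

In original units, one unit of $t'$ has length $h=\eps/n\asymp b^{-\gamma-1}$. By \eqref{eq:mu},
\begin{equation}\label{eq:echo}
Tm_0^2h^{-d/2}\asymp\eps^{5/2}b^{d/2-3/2-2\mu}\asymp b^{-(\gamma-1-4\mu^2)/2}=o(1).
\end{equation}
This is the estimate that requires $d\geq40$. It makes the echo in \eqref{eq:extC} small after a delay of order $h$.

\subsection{The next zero}

\begin{lemma}[\textbf{The innermost zero comes first}]\label{lem:next}\mbox{}\\
In the setting of Lemma~\ref{lem:wave}, let $\wt U$ be a radial $H^\infty$ solution of \eqref{eq:ext} with $S=0$ for $|t'|\leq1/2$. Assume that on this interval
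\begin{equation}\label{eq:close}
\begin{gathered}
|\wt U-U|\lesssim m_0|x|^{-\nu},\qquad\|\wt U-U\|_{H^M(\cA)}\lesssim m_0h^{-M},\\
[\wt U-U-w]\leq1\ \text{ on }\{r\leq R\}.
\end{gathered}
\end{equation}
If $b$ is large, then $\wt U$ is a stage with $\wt b\geq3b$ on some interval $\wt I\subset\{|t'|<1/2\}$. Moreover, $\wt U$ solves \eqref{eq:NLS} from $t'=-1/2$ to the left endpoint of $\wt I$.
\end{lemma}

\begin{proof}
Put $\psi=\wt U-U-w$.

\medskip
\noindent\textbf{Step 1, the first node.} For $r'$ near $j$, use the coordinate $Y=1-qJ(r')$. Let $\Sigma$ be the square $\{|t'|,|Y|\leq1/20\}$, on which $r'=j+O(1/q)$. By Item (2) of Lemma~\ref{lem:wave} and the bounds on $[\Psi]$ and $[\psi]$,
\begin{equation}\label{eq:square}
\wt U/\beta=1-e^{-it'}(1-Y)+O(q\delta)\quad\text{in }C^1(\Sigma).
\end{equation}
The differential of this map is within $1/4$ of that of $(t',Y)\mapsto Y+it'$, and its value at the origin is $O(q\delta)$. Hence $\wt U$ has a unique zero $(t_1,Y_1)=O(q\delta)$ in $\Sigma$, say at $r'=r_1$, and
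\begin{equation}\label{eq:bilip}
|\wt U|\geq\tfrac12|\beta|\,\big|(t'-t_1,Y-Y_1)\big|\quad\text{on }\Sigma.
\end{equation}

\medskip
\noindent\textbf{Step 2, the other nodes.} Suppose that $|\wt U|<2$ at a point with $|t'|\leq1/2$ and $r\leq R$. There the left side of \eqref{eq:second} is $O(1/a)=o(q\delta)$. The real part of \eqref{eq:second} gives $pJ(y)=\cos\theta+o(1)$, so that $J(y)=O(1/q)$. The imaginary part then gives $\sin\theta=q\lambda(yJ'(y)+o(1))$. Thus
\begin{equation}\label{eq:timing}
t'=q\lambda\big(yJ'(y)+o(1)\big),\qquad qJ(y)=1+o(1).
\end{equation}
In particular $t_1=-q\lambda(\kappa+o(1))$.

Put $t_2=-q\lambda(\kappa+\kappa_2)/2$. By \eqref{eq:kappa}, $t_2-t_1$ is positive and comparable to $q\delta$. If our point has $t'\leq t_2$, then
\[
J(y)=o(1),\qquad yJ'(y)\leq-(\kappa+\kappa_2)/2+o(1).
\]
Since $yJ'(y)\to0$ at infinity, \eqref{eq:kappa} forces $y=j+o(1)$. Then $qJ(r')=qJ(y)+O(q\delta)$, and \eqref{eq:timing} shows that the point lies in $\Sigma$. We have proved that
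\begin{equation}\label{eq:isolated}
|\wt U|\geq2\quad\text{on }\{-1/2\leq t'\leq t_2,\ r\leq R\}\setminus\Sigma.
\end{equation}

\medskip
\noindent\textbf{Step 3, new parameters.} Define new rescaled variables by $t'=t_1+r_1^2\,\wt t$ and $r'=r_1\wt r$, so that $\wt\eps=r_1^2h$. Define $\wt b>0$ and $|\wt\omega|=1$ by $\partial_{\wt t}\wt U=i\wt\omega\wt b$ at the zero. By \eqref{eq:square} and Item (1) of Lemma~\ref{lem:wave}, the identities
\[
\wt b=j^2|\beta|,\qquad\wt\omega=\beta/|\beta|,\qquad\wt a=q|\beta|,\qquad\partial_{\wt r}\wt U=\kappa q\beta\ \text{ at the zero}
\]
hold up to factors $1+O(b^{-c})$. This gives (B3) and $\wt b\geq3b$. By the choice of $c_1$ and $\mu\gamma=\gamma+1$,
\[
\wt X=X-\log(L/L_0)+o(1).
\]
So \eqref{eq:X} holds for the new parameters, again by Item (1).

For (B2), take $\wt U^\flat=U^\flat+w$ and $\wt\Psi=\Psi+\psi$. The conditions on $\wt U^\flat$ follow from Item (2), and $[\wt\Psi]\leq\log b+1\leq\log\wt b$.

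The new interval $\wt I$ is centered at $t'=t_1$ and has length $O(a^{-1/2})=o(q\delta)$ in the variable $t'$. It therefore ends before $t_2$. By \eqref{eq:bilip} and \eqref{eq:isolated}, $|\wt U|\geq2$ on $\{-1/2\leq t'\leq t_2,\ r\leq R\}$ outside the new box $\wt\cB$. For $R\leq r\leq r_0$ the same bound follows from \eqref{eq:centre} and \eqref{eq:margin}. For $r\geq r_0$ we have $\wt U-U=O(\eps)$, the times considered come after $\cB$, and $\sqrt\eps-O(\eps)\geq\sqrt{\wt\eps}$.

Hence (B1) holds with the new parameters on the whole interval $-1/2\leq t'\leq t_2$. By \eqref{eq:agree}, this also proves the last claim of the lemma. Finally, $\wt U$ is a reference solution at scale $\wt\eps$, since $m_0=o(h)$ and so
\[
\|\wt U\|_{H^M(\cA)}\leq\eps^{1-M}+O(m_0h^{-M})=o\big(\wt\eps^{\,1-M}\big).\qedhere
\]
\end{proof}

\subsection{Control of the true solution}

Let $u$ and the stage $U$ be as in Proposition~\ref{pro:step}, and put $S=F(u)-\Fe(x,u)$. Near the origin we shall use nothing about $S$ beyond its support and the bound $|S|\leq\|F\|_{L^\infty}$.

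\begin{lemma}[\textbf{Confinement}]\label{lem:confine}\mbox{}\\
On $I$ we have $S=S_\cB+S_{\rm in}$, where $S_\cB$ is a shell source and $S_{\rm in}$ is supported in $r\leq R$. Moreover, $\|S\|_*\lesssim m_0$.
\end{lemma}

\begin{proof}
Suppose that, on an initial subinterval of $I$,
\begin{equation}\label{eq:boot}
|u-U|\leq a/4\ \text{ for }R\leq r\leq r_0,\qquad|u-U|\leq\sqrt\eps\ \text{ for }r\geq r_0.
\end{equation}
By (B1), \eqref{eq:centre} and \eqref{eq:agree}, $S$ is supported there in $\cB\cup\{r\leq R\}$. By \eqref{eq:box}, the two parts have norms $O(m_0)$ and $O(\eps^{1+\nu/2}R^\nu)$. The second is also $O(m_0)$, because $R^\nu=b^{1-\nu/2}\leq\delta/a$.

Now \eqref{eq:extA} and \eqref{eq:margin} improve both bounds in \eqref{eq:boot} by a factor $o(1)$. By continuity in $L^\infty$, they hold on all of $I$. On $\cB$, Taylor's formula, (B2) and (B3) give
\[
u=\omega\big(\kappa a(r-1)+ibt\big)+O\big(1/\log b+a/b^2+\eps\big).
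\]
Since $F$ is Lipschitz and gauge invariant, \eqref{eq:shell} follows.
\end{proof}

We apply Lemma~\ref{lem:wave} to $S_\cB$ and use its notation. Let $R'=\sqrt n\,R\asymp b^{1/\nu}$. In the variables $(t',r')$, the operator $\cD$ has kernel $-ihK$. For $r',\rho'\leq R'$ and $\tau\geq1/2$, the derivatives of $K(\tau,r',\rho')$ of order at most two are $O(R'^4\tau^{-d/2})$. Therefore, for any $s'$,
\begin{equation}\label{eq:old}
\big[\cD(S_{\rm in}\mathbf1_{t'\leq s'})\big]\lesssim hR'^{\,d+8}=o(1)\quad\text{on }\{t'\geq s'+1/2,\ r\leq R\}.
\end{equation}

\begin{lemma}[\textbf{Extinction}]\label{lem:extinct}\mbox{}\\
We have $S=0$ for $-1\leq t'\leq-1/2$.
\end{lemma}

\begin{proof}
Let $s_k=-1-2^{1-k}$, which increases from $-3$ to $-1$. We prove by induction that
\begin{equation}\label{eq:shrink}
S=0\quad\text{on }\{s_k\leq t'\leq-1/2,\ r\geq2^{-k}R\}.
\end{equation}
The case $k=0$ follows from Lemma~\ref{lem:confine}. Assume \eqref{eq:shrink} up to the index $k$, and fix a point with
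\[
s_{k+1}\leq t'\leq-1/2,\qquad2^{-k-1}R\leq r\leq R.
\]
Let $u_l$ solve \eqref{eq:ext} with source $S\mathbf1_{t'\leq s_l}$ and the same initial value as $U$. We split
\[
u-U=(u_0-U)+\sum_{l<k}(u_{l+1}-u_l)+(u-u_k).
\]
By \eqref{eq:extC}, \eqref{eq:echo} and \eqref{eq:old}, the first term is $w+o(1)$.

Let $l<k$ and $S_l=S\mathbf1_{s_l\leq t'\leq s_{l+1}}$. This source lasts for $2^{-l}$ units of $t'$, is supported in $r\leq2^{-l}R$, and ends at least $2^{-l-1}$ units before our point. By \eqref{eq:box}, $\|S_l\|_*\lesssim2^{-l(d/2+1)}m_0$. The bound $|K|\lesssim\tau^{-d/2}$ and \eqref{eq:extC} give
\begin{align*}
|u_{l+1}-u_l|&\lesssim h(2^{-l}R')^d\,2^{l(d/2-1)}+2^{-l(d/2+1)}m_0\left(1+Tm_0(2^{-l}h)^{-d/2}\right)\\
&\lesssim2^{-l}\left(hR'^{\,d}+m_0+Tm_0^2h^{-d/2}\right).
\end{align*}
The sum over $l$ is $o(1)$, uniformly in $k$.

Finally, $\|S\mathbf1_{s_k\leq t'\leq-1/2}\|_*\lesssim\eps^{1+\nu/2}(2^{-k}R)^\nu$. By \eqref{eq:extA}, $u-u_k=O(\eps)$ at our point.

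Thus $u=U+w+o(1)$ there. Since $-2\leq t'\leq-1/2$, the imaginary part of \eqref{eq:second} gives $|U+w|\geq|\beta|(|\sin\theta|-o(1))\gtrsim a$. Hence $|u|\geq1$ and $S=0$ at this point. This completes the induction, and we conclude by letting $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:step}]
Let $\wt U$ solve \eqref{eq:ext} on $I$ with source $S\mathbf1_{t'\leq-1}$ and the same initial value as $U$. By Lemma~\ref{lem:extinct}, $\wt U=u$ up to $t'=-1/2$.

For $|t'|\leq1/2$, the source has been switched off for an original time at least $h/2$. Proposition~\ref{pro:ext}, together with \eqref{eq:echo} and \eqref{eq:old}, therefore gives \eqref{eq:close}. By Lemma~\ref{lem:next}, $\wt U$ is a stage on $\wt I$ and solves \eqref{eq:NLS} from $t'=-1/2$ to the start of $\wt I$. By uniqueness, $u$ enters this stage.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

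\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1, a background.} Take $b$ large, and choose $\eps$ so that $X=0$. In rescaled variables let
\[
\Gamma(t,r)=a(1+4it)^{-d/2}e^{-r^2/(1+4it)},
\]
which is a free wave. Let $U$ solve \eqref{eq:ext} with $S=0$ and $U=\varphi_0+\Gamma$ at $t=-\sigma$.

On $|x|\geq1$, each Sobolev norm of $\Gamma$ is smaller than any power of $\eps$. In the original variables, $\Psi=U-\Gamma$ solves $(i\partial_t+\Delta)\Psi=\Fe(x,\Psi+\Gamma)$. It is therefore bounded in $H^M$ on $I$, uniformly in $b$, and $\Psi=\varphi_0+O(\eps)$. So $U$ is a reference solution, and (B2) holds with $U^\flat=\Gamma$.

For $r^2\leq2\log a$ the argument of $\Gamma$ is $o(1)$, while $|\Gamma|\leq1$ for larger $r$. Hence $\operatorname{Re}U\geq2-O(\eps)$ on $|x|\leq1$, and (B1) holds as well.

\medskip
\noindent\textbf{Step 2, the data.} Let $S_\cB=F(\kappa a(r-1)+ibt)$, which is a smooth shell source. Let $U_1$ solve \eqref{eq:ext} with this source and the same initial value as $U$. By Proposition~\ref{pro:ext} and \eqref{eq:echo}, $U_1$ satisfies \eqref{eq:close}, with $o(1)$ in place of $1$ in the last bound.

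Let $\mathcal O$ be a small $H^M$ ball of radial $H^\infty$ functions centered at $U_1|_{t'=-1/2}$. For $u_0\in\mathcal O$, let $\wt U$ solve \eqref{eq:ext} with $S=0$ and $\wt U|_{t'=-1/2}=u_0$. By continuous dependence, Sobolev's inequality and \eqref{eq:strauss}, $\wt U$ still satisfies \eqref{eq:close} if the ball is small enough. By Lemma~\ref{lem:next}, the solution $u$ of \eqref{eq:NLS} with the same value at $t'=-1/2$ enters a stage whose interval lies in $\{|t'|<1/2\}$.

\medskip
\noindent\textbf{Step 3, iteration.} Suppose that $u$ belongs to $C_tH^\infty$ on the compact interval $\{|t'|\leq1/2\}$. Then it is bounded there. By Proposition~\ref{pro:step}, it enters an infinite sequence of stages within this interval, with parameters $b_k\to\infty$. By \eqref{eq:centre}, $|u|\geq c_1b_k^\mu/2$ at the origin when the $k$-th stage begins. This is a contradiction.

Hence the lifespan of $u$ is at most $h$, which is less than $T_0$ for $b$ large. The continuation criterion shows that $u$ is unbounded. Finally, $\mathcal O$ contains radial $C_c^\infty$ functions by density.
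\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
If $u_\infty$ is large, we may normalize so that $u_\infty=3$ and $f=0$ on $[1,\infty)$. Repeat the proof in $3+H^\infty$, with $\varphi_0\equiv3$, $c_0=1$ and $\Fe\equiv0$. Then \eqref{eq:agree} still holds. Proposition~\ref{pro:ext} reduces to \eqref{eq:crude} and Lemma~\ref{lem:smooth} with $f_0=0$, because now $v=\cD(S_1-S_2)$. Item (ii) of Assumption~\ref{asm:f} was used only to obtain \eqref{eq:agree}, so the rest of the argument is unchanged.
\end{proof}

\appendix

\section{Slopes at the nodes of the radial wave}

\begin{lemma}[\textbf{Decreasing slopes}]\label{lem:bessel}\mbox{}\\
If $d>3$, then $|yJ'(y)|$ is strictly decreasing along the positive zeros $y$ of $J$.
\end{lemma}

\begin{proof}
Let $y_1<y_2$ be consecutive zeros. Multiplying the equation for $J$ by $rJ$ and integrating gives $\int_{y_1}^{y_2}rJ^2=\int_{y_1}^{y_2}rJ'^2$. The equation also gives
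\[
\big(r^2(J^2+J'^2)\big)'=2rJ^2-2(d-2)rJ'^2.
\]
Therefore
\[
y_2^2J'(y_2)^2-y_1^2J'(y_1)^2=-2(d-3)\int_{y_1}^{y_2}rJ'^2\,dr<0.\qedhere
\]
\end{proof}

\end{document}
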